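# Complex exponentiation is quasiminimal up to powers of 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Zilber's quasiminimality and exponential-algebraic closedness conjectures for the complex exponential taken modulo a cyclic group. Every subset of $\mathbb C$ definable from $+$, $\cdot$ and the relation $w\in 2^{\mathbb Z}e^z$ is countable or co-countable, and every rotund variety contains a Zariski dense set of points with $w_i\in 2^{\mathbb Z}e^{z_i}$. Results of this kind were known only modulo groups that are dense in $\mathbb C^\times$.

## 1. Introduction

A structure is *quasiminimal* if every subset that is first-order definable with parameters is countable or co-countable. Call it *Aut-quasiminimal* if the same holds for every subset invariant under the automorphisms fixing some countable set. Zilber conjectured that $\mathbb C_{\exp}=(\mathbb C,+,\cdot,\exp)$ is quasiminimal. This is open. The analogue for an arbitrary entire function is false [Dem].

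Write $G^n=\mathbb G_a^n\times\mathbb G_m^n$, with coordinates $(z,w)$. Integer matrices act on $G^n$, linearly on $z$ and by monomials on $w$. An irreducible variety $V\subseteq G^n$ is *rotund* if $\dim (M\cdot V)\ge\operatorname{rk}M$ for every integer matrix $M$. It is *free* if no $m\cdot z$ and no $w^m$ with $m\in\mathbb Z^n\setminus\{0\}$ is constant on it. Zilber's *exponential-algebraic closedness* conjecture [Z] says that every free rotund variety contains a point $(z,e^z)$. Bays and Kirby [BK] showed that it implies quasiminimality.

### Previous results

Exponential-algebraic closedness is known when the projection of $V$ to the $z$-coordinates is dominant (Brownawell–Masser [BM]; see also [AKM]) or is a curve (Mantova–Masser [MM]). It is also known when $V$ is the product of a linear space and a subvariety of the torus (Gallinaro [Ga]). The last result gives quasiminimality of the complex field with all complex powers (Gallinaro–Kirby [GK]), a structure in which exponentiation cannot be iterated. Boxall [Bo] treated sets defined existentially by one exponential equation.

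The best result covering all rotund varieties and all formulas is due to Kirby [K19]. For a subgroup $H\le\mathbb C^\times$, put
$$\Gamma_H=\{(z,w): w\in He^z\},\qquad \mathbb C_H=(\mathbb C,+,\cdot,\Gamma_H).$$
Zilber's conjectures concern $H=1$. Kirby proved that free rotund varieties meet $\Gamma_H^n$ when $H$ is **dense** in $\mathbb C^\times$. He deduced that $\mathbb C_H$ is Aut-quasiminimal for $H=\exp(\mathbb Q+2\pi i\mathbb Q)$. His proof shows that the image of $V$ under $(z,w)\mapsto we^{-z}$ contains an open set. It gives no control on the size of that set, so it needs density.

### New results

We replace the dense group by a discrete cyclic one. Write $\Gamma_q$ and $\mathbb C_q$ when $H=q^{\mathbb Z}$.

**Theorem A.** *Let $q\in\mathbb C^\times$ with $|q|\ne1$. Then $\mathbb C_q$ is quasiminimal, and remains so when all countable subsets of all $\mathbb C^n$ are added as predicates. In particular, $\mathbb C_H$ is quasiminimal for every countable group $H$ not contained in the unit circle.*

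**Theorem B.** *Let $V\subseteq G^n$ be a rotund complex variety and $U\subseteq V$ a nonempty Zariski open set. For every $\rho>0$ there are a polydisc $P\subset\mathbb C^n$ of radius $\rho$ and a holomorphic map $(z,w):P\to U$ with*
$$w(a)=\exp\bigl(z(a)+a\bigr)\qquad(a\in P).$$
*Consequently $V\cap\Gamma_q^n$ is Zariski dense in $V$ whenever $|q|\neq1$.*

**Corollary C.** *If $H$ is countable, divisible and not contained in the unit circle, then $\mathbb C_H$ is Aut-quasiminimal. This applies to $H=\exp(\mathbb Q)$.*

The structure $\mathbb C_q$ is very close to $\mathbb C_{\exp}$. The set $\Gamma_q$ is a closed analytic subgroup of $G^1(\mathbb C)$, and its identity component is the graph of $\exp$. This graph also equals $\bigcap_{N\ge1}N\cdot\Gamma_q$, so it is defined in $\mathbb C_q$ by a countable conjunction. Hence
$$\operatorname{Aut}(\mathbb C_2)=\operatorname{Aut}(\mathbb C_{\exp}).$$
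Theorem A therefore proves quasiminimality for a reduct of $\mathbb C_{\exp}$ with the same automorphism group. We do not prove Zilber's conjectures for $H=1$; Section 6 explains what remains.

### Method

Our use of places resembles an idea of Bays and Zilber [BZ, §4]. When fields come from an *independent system*, one can specialise one transcendental by a place while keeping control of all the fields at once, and then argue by induction.

Here the fields to be controlled are the function fields of all the projections $M\cdot V$. They are not independent. We first replace $V$ by a product of independent fibres that is still rotund (Lemma 2). Specialising one factor then yields a place of $\mathbb C(V)$ that fixes every $z_i$ and preserves rotundity in one dimension less (Proposition 4). Theorem B follows by induction on $n$.

The minimisation in Lemma 2 is in the spirit of combinatorial relaxation for matrix pencils [Mu]. Rotund degenerations were used for products with a linear space in [Ga]. The back-and-forth argument for Theorem A follows the predimension method of [Z, K09, BK]. We run it in an ultrapower because $\Gamma_q$ is not divisible.

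## 2. Preliminaries

All fields have characteristic zero. We use four published results.

**(F1)** (Ax [Ax, Theorem 3].) Let $\Delta$ be a set of derivations of a field $F$, with common kernel $C$. Let $z_1,\dots,z_n\in F$ be $\mathbb Q$-linearly independent modulo $C$, and let $w_i\in F^\times$ satisfy $\partial w_i=w_i\,\partial z_i$ for all $\partial\in\Delta$. Then
$$\operatorname{td}_C C(z,w)\ge n+\operatorname{rank}(\partial z_i)_{\partial,i}.$$

**(F2)** ([K10, Theorem 1.1] and [Z, Lemma 5.12].) An *E-derivation* is a derivation $\partial$ of $\mathbb C$ with $\partial e^x=e^x\partial x$ for all $x$. If $X\subset\mathbb C$ is countable, then the common kernel of the E-derivations vanishing on $X$ is countable.

**(F3)** (Deligne [Del, §§2.3, 3.2].) Let $S$ be a smooth projective complex variety and $D$ a normal crossings divisor. Global $g$-forms with logarithmic poles along $D$ are closed and inject into $H^g(S\setminus D,\mathbb C)$. Morphisms of smooth varieties induce maps on cohomology that are strict for the weight filtration. The group $H^g(S)$ is pure of weight $g$, and $H^g(\mathbb G_m^r)$ is pure of weight $2g$.

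**(F4)** ([ZS, Ch. VI, §14].) Let $L/\mathbb C$ be a function field of transcendence degree $n$. The residue field of a nontrivial valuation of $L/\mathbb C$ has transcendence degree at most $n-1$. If equality holds, the valuation is the order of vanishing along a prime divisor on a normal model of $L$.

Let $k$ be algebraically closed and let $p=(z,w)$ be a point of $G^n$ in an extension field. For subspaces $M,M'\subseteq\mathbb Q^n$, put
$$k_p(M,M')=k\bigl(m\cdot z,\ w^{m'} : m\in M\cap\mathbb Z^n,\ m'\in M'\cap\mathbb Z^n\bigr)^{\rm alg}.$$
Call $p$ *rotund over $k$* if its locus over $k$ is rotund. Equivalently, $\operatorname{td}_k k_p(M,M)\ge\dim M$ for all $M$. Put
$$\omega_i=\frac{dw_i}{w_i}-dz_i .$$
The following is a standard consequence of Ax's theorem.

**Lemma 1.** *The point $p$ is rotund over $k$ if and only if $\omega_1,\dots,\omega_n$ are linearly independent in $\Omega_{F/k}$, where $F=k(p)^{\rm alg}$.*

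*Proof.* The forms $m\cdot\omega$ with $m\in M$ come from $k_p(M,M)$. So independence implies rotundity.

Conversely, let $p$ be rotund and let $r$ be the rank of the $\omega_i$. The space $\Delta$ of derivations of $F/k$ annihilated by all $\omega_i$ has dimension $\operatorname{td}_kF-r$. Let $C$ be its common kernel and put $M=\{m:m\cdot z\in C\}$. Then $k_p(M,M)\subseteq C$, so $\operatorname{td}_kC\ge\dim M$. An element of $\Delta$ is determined by its values on $z$. Applying (F1) to a basis of a complement of $M$ gives
$$\operatorname{td}_CF\ge (n-\dim M)+(\operatorname{td}_kF-r).$$
Adding the two inequalities gives $r\ge n$. ∎

## 3. A place that preserves rotundity

In this section $p=(z,w)$ has transcendence degree $n$ over $k$.

### 3.1 Passing to independent factors

A *flag* is an increasing sequence $(A_i)_{i\in\mathbb Z}$ of subspaces of $\mathbb Q^n$, equal to $0$ for small $i$ and to $\mathbb Q^n$ for large $i$. Repetitions are allowed. After shifting the index and changing coordinates by $\mathrm{GL}_n(\mathbb Z)$, we may assume
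$$A_0=0,\qquad A_i=\mathbb Q^{n_1}\oplus\dots\oplus\mathbb Q^{n_i},\qquad A_s=\mathbb Q^n .$$
Split $z,w,\omega$ into the corresponding blocks $z^{(i)},w^{(i)},\omega^{(i)}$. Blocks with $i\notin\{1,\dots,s\}$ are empty. Put $K_i=k_p(A_i,A_{i-1})$, so that
$$K_0=k,\qquad K_{i+1}=K_i\bigl(w^{(i)},z^{(i+1)}\bigr)^{\rm alg},\qquad K_{s+1}=k(p)^{\rm alg}.$$
Note the shift of index between $w$ and $z$. Let $Y_i$ be the locus of $(w^{(i)},z^{(i+1)})$ over $K_i$. Each coordinate of $G^n$ belongs to exactly one $Y_i$, so
$$Y=Y_0\times\dots\times Y_s\subseteq G^n$$
is an irreducible variety of dimension $n$ over $K_{s+1}$.

Let $B=\bigoplus B_i$, with $B_i\subseteq\mathbb Q^{n_i}$, be a graded subspace. Let $d_i(B)$ be the transcendence degree over $K_i$ of the elements
$$(w^{(i)})^m\quad(m\in B_i\cap\mathbb Z^{n_i}),\qquad m\cdot z^{(i+1)}\quad(m\in B_{i+1}).$$
It is the dimension of a projection of $Y_i$.

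For any subspace $M\subseteq\mathbb Q^n$, put $M_i=M\cap A_i$. Let $\operatorname{gr}M$ be the graded subspace whose $i$-th part is the projection of $M_i$ to $\mathbb Q^{n_i}$. Then
$$\operatorname{td}_k k_p(M_{j+1},M_j)\ \ge\ \sum_{i=0}^{j}d_i(\operatorname{gr}M)\qquad(0\le j\le s).\tag{1}$$
Indeed, $k_p(M_{i+1},M_i)$ has transcendence degree $d_i(\operatorname{gr}M)$ over $K_i$. It has at least that transcendence degree over the subfield $k_p(M_i,M_{i-1})$ of $K_i$, and we sum over $i$. Inequality (1) and its proof involve only the blocks $z^{(i)}$ with $i\le j+1$ and $w^{(i)}$ with $i\le j$.

**Lemma 2.** *If $p$ is rotund over $k$, there is a flag for which $Y$ is rotund.*

*Proof.* For a flag $A$, put
$$\Phi(A)=\sum_{i\in\mathbb Z}\bigl(\operatorname{td}_k k_p(A_i,A_{i-1})-\dim A_{i-1}\bigr).$$
Almost all terms vanish. Every term is nonnegative, because $p$ is rotund and $A_{i-1}\subseteq A_i$. Choose $A$ minimising $\Phi$.

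Given a graded subspace $B$, consider the flag $A'_i=A_{i-1}\oplus B_i$. It satisfies
$$\operatorname{td}_k k_p(A'_{i+1},A'_i)-\dim A'_i=(\operatorname{td}_kK_i-\dim A_{i-1})+d_i(B)-\dim B_i .$$
Summing over $i$ and using minimality gives $\sum_i d_i(B)\ge\dim B$.

Now apply (1), with $j=s$, to a generic point of $Y$ over $K_{s+1}$. Since $Y$ is a product, the numbers $d_i$ for this point are the same as for $p$. As $\dim\operatorname{gr}M=\dim M$, the point is rotund. ∎

### 3.2 Specialising one factor

**Lemma 3.** *Let $E$ be algebraically closed, and let $L=E(u_1,\dots,u_r)$ have transcendence degree $g\ge1$, with all $u_a\neq0$. Suppose that*
$$\eta(u)=\sum_{|I|=g}c_I\bigwedge_{a\in I}\frac{du_a}{u_a},\qquad c_I\in E,$$
*is nonzero. Then there is a discrete valuation $v$ of $L/E$, with uniformiser $\pi$ and residue field $\kappa$ of transcendence degree $g-1$, with the following property. Write $u_a=\pi^{v(u_a)}b_a$, and put $u'_a=t^{v(u_a)}\bar b_a\in\kappa(t)$, where $t$ is an indeterminate. Then $\eta(u')\ne0$, and some $v(u_a)$ is nonzero.*

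*Proof.* By the Lefschetz principle we may take $E=\mathbb C$. Choose a smooth projective model $S$ of $L$ and a normal crossings divisor $D$ outside which all $u_a$ are units. Then $\eta(u)$ is a logarithmic form.

Suppose it is regular on $S$. Its class in $H^g(S\setminus D)$ then comes both from $H^g(S)$ and from $H^g(\mathbb G_m^r)$. Since $g<2g$, strictness forces the class to vanish. By (F3) we get $\eta(u)=0$, a contradiction.

So $\eta(u)$ has a pole along some component of $D$. Let $v$ be the corresponding valuation. Expanding gives
$$\eta(u)=\frac{d\pi}{\pi}\wedge\eta_1(b)+\eta(b),$$
where $\eta_1$ is the contraction of $\eta$ with the vector $(v(u_a))_a$. The residue $\eta_1(\bar b)$ is nonzero, so this vector is nonzero. Also $\eta(\bar b)=0$, because $\operatorname{td}_E\kappa=g-1$. Hence $\eta(u')=\frac{dt}{t}\wedge\eta_1(\bar b)\ne0$. ∎

**Proposition 4.** *Let $p=(z,w)$ be rotund over $k$, of transcendence degree $n$. Suppose that $z_1,\dots,z_n$ are algebraically dependent over $k$. Then there is a discrete valuation $v$ of $k(p)$, trivial on $k(z)$, such that:*

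1. *the vector $\mu=(v(w_1),\dots,v(w_n))$ is nonzero;*
2. *for every subspace $M\subseteq\mu^\perp$ of $\mathbb Q^n$, the residues of the elements $m\cdot z$ and $w^m$, for $m\in M\cap\mathbb Z^n$, have transcendence degree at least $\dim M$ over $k$.*

*Proof.* Choose a flag as in Lemma 2. By Lemma 1, the $\omega_i$ form a basis of the rational 1-forms on $Y$.

*Step 1: choosing the factor.* Since $z$ is algebraically dependent, there is a largest $j\in\{0,\dots,s\}$ such that $z^{(j+1)}$ is not a transcendence basis of $K_{j+1}/K_j$.

For $i>j$, the forms $dz^{(i+1)}$ are a basis of the 1-forms on $Y_i$. So on $Y$ the entries of $\omega^{(i)}$ lie in the span of $dz^{(i)}$ and $dz^{(i+1)}$. By counting dimensions, $\omega^{(j+1)},\dots,\omega^{(s)}$ and $dz^{(j+1)},\dots,dz^{(s)}$ have the same span. It follows that the forms
$$\omega^{(1)},\dots,\omega^{(j)},\ dz^{(j+1)}\tag{2}$$
are linearly independent. They live on $Y_{<}\times Y_j$, where $Y_<=Y_0\times\dots\times Y_{j-1}$. This variety has dimension
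$$n-\sum_{i>j}n_{i+1}=n_1+\dots+n_{j+1},$$
so the forms (2) are a basis of its 1-forms.

In particular $z^{(j+1)}$ is algebraically independent over $K_j$. Put
$$E=K_j(z^{(j+1)})^{\rm alg},\qquad L=E(w^{(j)}).$$
By the choice of $j$, we have $g:=\operatorname{td}_EL\ge1$.

*Step 2: specialising it.* Let $\Theta$ be the wedge of the forms (2). It is a translation-invariant form on the ambient group. Both $Y_<$ and $Y_j$ are defined over the algebraically closed field $K_j$. So there is a smooth point $y\in Y_<(K_j)$ such that the restriction of $\Theta$ to $Y_<\times Y_j$ does not vanish identically along $\{y\}\times Y_j$.

Contracting $\Theta$ with a basis of $T_yY_<$ gives the following invariant form on the ambient group of $Y_j$:
$$\eta(w^{(j)})\wedge\bigwedge dz^{(j+1)}.$$
Here $\eta$ has the shape in Lemma 3, with degree $g$ and coefficients in $K_j$. The displayed form is nonzero on $Y_j$, which means that $\eta(w^{(j)})\ne0$ in $\Omega^g_{L/E}$.

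Apply Lemma 3 with $u=w^{(j)}$. We obtain $v$, $\kappa$ and a tuple $w'^{(j)}$ in $\kappa(t)$ with $\eta(w'^{(j)})\ne0$. This tuple has transcendence degree exactly $g$ over $E$. Let $Y'_j$ be the locus of $(w'^{(j)},z^{(j+1)})$ over $K_j$. Then $\dim Y'_j=\dim Y_j$, and the displayed form is nonzero on $Y'_j$. Hence the forms (2) are linearly independent on $Y_<\times Y'_j$.

Put $w'^{(i)}=w^{(i)}$ for $i<j$. Let $p'$ consist of $z^{(1)},\dots,z^{(j+1)}$ and $w'^{(1)},\dots,w'^{(j)}$. Its factors are $Y_0,\dots,Y_{j-1},Y'_j$. Denote the corresponding numbers by $d'_i$.

Given a subspace $M$, put $B=\operatorname{gr}M$. On $Y_<\times Y'_j$, the forms
$$m\cdot\omega^{(i)}\quad(m\in B_i,\ i\le j),\qquad m\cdot dz^{(j+1)}\quad(m\in B_{j+1})$$
span a space of dimension $\dim M_{j+1}$. They lie in the span of the differentials of the functions counted by $d'_0(B),\dots,d'_j(B)$. So (1) gives
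$$\operatorname{td}_k k_{p'}(M_{j+1},M_j)\ \ge\ \sum_{i=0}^jd'_i(B)\ \ge\ \dim M_{j+1}.\tag{3}$$

*Step 3: extending the place.* The tuple $z^+=(z^{(j+2)},\dots,z^{(s)})$ is algebraically independent over $L$, and $k(p)$ lies in a finite extension of $L(z^+)$. Extend $v$ to $L(z^+)$ by the Gauss valuation, so that the residues of $z^+$ are algebraically independent over $\kappa$. Extend further to the finite extension, and restrict to $k(p)$. The resulting valuation is discrete and trivial on $k(z)$, and $\mu\ne0$ by Lemma 3.

Let $M\subseteq\mu^\perp$. For integral $m\in M_j$, the residue of $w^m$ is $w'^m$. For $m\in M_{j+1}$, the element $m\cdot z$ lies in $E$. All these residues lie in $\kappa$, and by (3) they have transcendence degree at least $\dim M_{j+1}$ over $k$.

Finally, let $m$ run through a basis of $M$ modulo $M_{j+1}$. Up to adding elements of $E$, the $m\cdot z$ are linearly independent linear forms in $z^+$. Their residues are therefore algebraically independent over $\kappa$. The total transcendence degree is at least $\dim M$. ∎

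## 4. Proof of Theorem B and Corollary C

By Lemma 1, the $\omega_i$ are independent at some smooth point of $U$. Cutting $V$ by general hyperplanes through that point, we may assume $\dim V=n$. Since $\rho$ is arbitrary, the assertion is invariant under $\mathrm{GL}_n(\mathbb Z)$. We use induction on $n$, the case $n=0$ being trivial.

**Case 1: the $z_i$ are algebraically independent on $V$.** This case is essentially the argument of [BM].

There is a nonzero polynomial $f(z)$ such that $U\cap\{f\ne0\}$ is a finite étale cover of $\{f\ne0\}\subseteq\mathbb C^n$. The functions $w_i^{\pm1}$ are then integral over $\mathbb C[z,1/f]$. Choose $\xi\in\mathbb C^n$ at which the top-degree part of $f$ is nonzero. For some $\varepsilon>0$ and all large $R$, we have $|f|\ge1$ on the polydisc with centre $R\xi$ and radius $2\varepsilon R$.

Over this polydisc choose a holomorphic section $w=\exp h(z)$ of the cover. Integrality gives $|\operatorname{Re}h|=O(\log R)$. By the gradient estimate for harmonic functions, $\|dh\|=O(\log R/R)$ on the closed concentric polydisc $P_R$ of radius $\varepsilon R$.

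Let $R$ be large and let $a$ be within $\varepsilon R/2$ of $h(R\xi)-R\xi$ in the sup norm. Then $z\mapsto h(z)-a$ is a contraction of $P_R$. Its fixed point $z(a)$ depends holomorphically on $a$ and satisfies $h(z(a))=z(a)+a$. It suffices to take $\varepsilon R/2>\rho$.

**Case 2: the $z_i$ are algebraically dependent on $V$.** Apply Proposition 4 to the generic point of $V$ over $\mathbb C$. Normalise $v$ to have value group $\mathbb Z$, and change coordinates so that $\mu=(0,\dots,0,r)$ with $r\ge1$. Write $z',w'$ for the first $n-1$ coordinates.

The residue of $(z',w')$ is a rotund point of $G^{n-1}$. By (F4) it has transcendence degree exactly $n-1$, and $v=\operatorname{ord}_D$ for a prime divisor $D$ on a model $\widetilde V$ of $\mathbb C(V)$. Shrinking $\widetilde V$ around the generic point of $D$, we may assume that:

- $\widetilde V$ and $D$ are smooth, and the ideal of $D$ is generated by a function $\pi$;
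- all $z_i$ are regular, and $w_1,\dots,w_{n-1}$ and $w_n/\pi^r$ are units;
- $(z,w)$ maps $\widetilde V\setminus D$ into $U$.

The closure $V'\subseteq G^{n-1}$ of the image of $D$ under $(z',w')$ is rotund of dimension $n-1$. Choose a nonempty smooth open set $U'\subseteq V'$ on which $\omega_1\wedge\dots\wedge\omega_{n-1}$ has no zero, and over which $D\to V'$ is finite étale.

Apply the induction hypothesis to $U'$ with radius $3\rho$, and lift the resulting map to $D$. This gives a holomorphic map $\sigma_0:P'\to D$ on a polydisc of radius $3\rho$. The map
$$\Psi=(w'e^{-z'},\pi):\widetilde V\to(\mathbb C^\times)^{n-1}\times\mathbb C$$
satisfies $\Psi(\sigma_0(a'))=(e^{a'},0)$. By the choice of $U'$, it is a local biholomorphism at every point $\sigma_0(a')$.

By the implicit function theorem and compactness, $\sigma_0$ extends to a holomorphic map $\sigma_1(a',\tau)$ with
$$\Psi(\sigma_1(a',\tau))=(e^{a'},\tau).$$
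Here $a'$ ranges over the concentric polydisc of radius $2\rho$, and $\tau$ over a small disc about $0$.

Along $\sigma_1$ we have $w_ne^{-z_n}=\tau^r\exp h(a',\tau)$ for a holomorphic function $h$. Take $\tau\exp(h/r)$ as a new coordinate in place of $\tau$. Shrinking the disc, we obtain a holomorphic map $\sigma_2(a',\tau)$, defined for $a'$ in the concentric polydisc of radius $\rho$, along which
$$w'e^{-z'}=e^{a'},\qquad w_ne^{-z_n}=\tau^r .$$
For $\tau\ne0$ it takes values outside $D$. Substitute $\tau=\exp(a_n/r)$, where $a_n$ ranges over a disc of radius $\rho$ far enough to the left. This gives the required map and completes the induction.

If $|q|\ne1$, then $\Lambda=2\pi i\mathbb Z+\mathbb Z\log q$ is a lattice in $\mathbb C$. Every sufficiently large polydisc contains a point of $\Lambda^n$, and such a point gives an element of $U\cap\Gamma_q^n$. This proves Theorem B. ∎

*Proof of Corollary C.* We use the following criterion: if $H$ is countable and divisible, and every free rotund variety of dimension $n$ in $G^n$ meets $\Gamma_H^n$, then $\mathbb C_H$ is Aut-quasiminimal. This is [BK, Corollary 11.7], applied to $\mathbb C_H$ as in [K19, §§3–4]. Theorem B supplies the hypothesis. ∎

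## 5. Proof of Theorem A

Fix a formula $\varphi(x)$. Let $X\subset\mathbb C$ be a countable set containing $q$, the parameters of $\varphi$, and all coordinates of points of the countable predicates in $\varphi$. Let $K$ be the common kernel of the E-derivations vanishing on $X$. It is countable by (F2). We show that $\varphi$ has the same truth value at all points of $\mathbb C\setminus K$. The last sentence of Theorem A then follows, since $\Gamma_H$ is definable from $\Gamma_q$ and $H$ when $q\in H$.

### 5.1 The ultrapower

Take an ultrapower along a nonprincipal ultrafilter on $\mathbb N$. Put $F={}^*\mathbb C$ and $C={}^*K$. We keep $\exp$, the set ${}^*\mathbb Z$ and the map $\ell\mapsto q^\ell$ on ${}^*\mathbb Z$. The resulting structure is $\aleph_1$-saturated.

An *internal derivation* is an ultraproduct of E-derivations vanishing on $X$. The internal derivations respect $\exp$, and their common kernel is $C$. Thus $C$ is algebraically closed and closed under $\exp$. Put
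$$Z_0=\bigcap_{N\ge1}N\cdot{}^*\mathbb Z,\qquad Q=q^{Z_0}\subset C^\times,$$
where $N$ ranges over the standard positive integers. The group $Z_0$ is divisible.

**Lemma 5.** *Let $V\subseteq G^n$ be a rotund variety of dimension $n$ over $F$. Every nonempty Zariski open $U\subseteq V$ contains a point $(x,q^\ell\exp x)$ with $\ell\in{}^*\mathbb Z^n$.*

*Proof.* For polynomials $f_1,\dots,f_n,g$ in $(z,w)$, consider the set
$$\{f_1=\dots=f_n=0,\ gJ\ne0\}\subseteq G^n,\qquad J=\det\Bigl(\frac{\partial f_i}{\partial z_j}+w_j\frac{\partial f_i}{\partial w_j}\Bigr).$$
The condition $J\neq0$ says that the $df_i$ and the $\omega_j$ together are linearly independent. By Lemma 1, $U$ contains a nonempty set of this form.

Over $\mathbb C$, a nonempty set of this form contains a nonempty open subset of a rotund variety, again by Lemma 1. So it meets $\Gamma_q^n$ by Theorem B. For polynomials of bounded degree this is a first-order statement, and it transfers to $F$. ∎

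### 5.2 Partial isomorphisms

A *space* is a $\mathbb Q$-subspace $A\subseteq F$ that contains $C$ and has $\dim_{\mathbb Q}A/C$ finite. Put
$$F_A=C(A,\exp A)^{\rm alg},\qquad \delta(A)=\operatorname{td}_CF_A-\dim_{\mathbb Q}A/C .$$
By (F1), $\delta\ge0$. Submodularity of transcendence degree gives
$$\delta(A+B)+\delta(A\cap B)\le\delta(A)+\delta(B).$$
Call $A$ *strong* if $\delta(B)\ge\delta(A)$ for every space $B\supseteq A$. The space $C$ is strong. Every space lies in a strong one: take a space containing it with least $\delta$.

A *good map* $\theta:A\to A'$ between strong spaces is a field isomorphism $F_A\to F_{A'}$ over $C$ such that
$$\theta(A)=A',\qquad \theta(\exp a)\in Q\exp\theta(a)\quad\text{for all }a\in A .$$
Then $\delta(A)=\delta(A')$, and $\theta^{-1}$ is good. The restriction $\theta|_A$ preserves, in both directions, the graphs of $+$ and $\cdot$, the relation ${}^*\Gamma_q$, and every relation on $C$.

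**Lemma 6.** *Let $A$ be strong, and suppose that an internal derivation $\partial$ vanishes on $A$ but not on $b$. Then $A+\mathbb Qb$ is strong, and $b,\exp b$ are algebraically independent over $F_A$. Such an element $b$ exists for every strong $A$.*

*Proof.* Let $B\supseteq A+\mathbb Qb$ be a space and put $B_0=B\cap\ker\partial$. Since $F_{B_0}\subseteq\ker\partial$, (F1) gives
$$\delta(B)\ge\delta(B_0)+1\ge\delta(A)+1 .$$
Trivially $\delta(A+\mathbb Qb)\le\delta(A)+1$, and the first two claims follow.

For existence, represent a basis of $A/C$ by a sequence of finite tuples $a_\nu$. By (F2) there are $b_\nu\in\mathbb C$ and E-derivations $\partial_\nu$ that vanish on $X\cup a_\nu$ but not on $b_\nu$. Take their ultraproducts. ∎

**Lemma 7.** *Let $\theta:A\to A'$ be good, and let $B\supsetneq A$ be a space with $\delta(B)=\delta(A)$. Then $B$ is strong and $\theta$ extends to a good map on $B$.*

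*Proof.* The space $B$ is strong because $A$ is. Choose a basis $a$ of $A/C$, of length $r$, and a basis $b$ of $B/A$, of length $n$.

*The varieties.* Let $W\subseteq G^{r+n}$ be the locus of $(a,b;\exp a,\exp b)$ over $C$. It has dimension $r+n+\delta(B)$. It is rotund because $\delta\geq0$, so $\omega_1,\dots,\omega_{r+n}$ are independent on $W$.

Let $m\in\mathbb Z^{r+n}$ be nonzero. Some internal derivation does not vanish on $m\cdot(a,b)$. It gives a tangent vector at the generic point of $W$ that is annihilated by every $\omega_i$ but not by $m\cdot dz$. Hence the set
$$W_m=\{\text{smooth points of }W\text{ at which }\omega_1,\dots,\omega_{r+n},\ m\cdot dz\text{ are independent}\}$$
is nonempty, Zariski open and defined over $C$.

For $N\ge1$, let $V_N$ be the locus of $p_N=(b/N,\exp(b/N))$ over $F_A$. It has dimension $n$ because $\delta(B)=\delta(A)$. It is rotund because $A$ is strong.

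*Choosing the image of $b$.* We claim that there are $b'\in F^n$ and $\ell\in{}^*\mathbb Z^n$ such that:

- **(a)** for every $N$, we have $\ell\in N\cdot{}^*\mathbb Z^n$ and $p'_N:=\bigl(b'/N,\ q^{\ell/N}\exp(b'/N)\bigr)\in\theta(V_N)$;
- **(b)** for every $m\ne0$, we have $p':=\bigl(\theta a,\ b';\ \theta(\exp a),\ q^\ell\exp b'\bigr)\in W_m$.

These are countably many definable conditions, so by saturation it suffices to satisfy finitely many. Let $N$ be a common multiple of the integers that occur in the chosen conditions (a). Consider the points $(x,y)\in V_N$ such that $(a,Nx;\exp a,y^N)$ lies in each chosen $W_m$. They form an open subset of $V_N$ that is defined over $F_A$ and contains $p_N$. By Lemma 5, its conjugate under $\theta$ contains a point $(x,q^{\ell_0}\exp x)$. Put $b'=Nx$ and $\ell=N\ell_0$. For $N'\mid N$, multiplication by $N/N'$ maps $V_N$ into $V_{N'}$, so all the chosen conditions hold. This proves the claim. By (a), $\ell\in Z_0^n$.

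*Linear independence.* Let $B'$ be the span of $A'$ and $b'$. Let $W'\subseteq W$ be the locus of $p'$ over $C$, so that $\dim W'=\operatorname{td}_CF_{B'}$. Let $T\subseteq T_{p'}W$ and $T'\subseteq T_{p'}W'$ be the subspaces annihilated by all the $\omega_i$. Then $T'\subseteq T$, and $\dim T=\delta(B)$ by (b).

If $m\cdot(\theta a,b')\in C$, then both $m\cdot z$ and $w^m$ are constant on $W'$. So the $\omega_i$ have rank at most $\dim_{\mathbb Q}B'/C$ on $W'$. Therefore
$$\dim T'\ge\delta(B')\ge\delta(A')=\delta(B),$$
and $T'=T$. A relation $m\cdot(\theta a,b')\in C$ with $m\neq0$ would now make $m\cdot dz$ vanish on $T$, contradicting (b). Hence $b'$ is linearly independent over $A'$.

*The extension.* Since $A'$ is strong, $F_{B'}$ has transcendence degree at least $n$ over $F_{A'}$. So each $p'_N$ is generic in $\theta(V_N)$ over $F_{A'}$. Hence $\delta(B')=\delta(A')$, and $B'$ is strong. The assignments $p_N\mapsto p'_N$ are compatible and extend $\theta$ to a field isomorphism. Extend it to the algebraic closures $F_B\to F_{B'}$. This map is good, because $q^{\ell/N}\in Q^n$ for every $N$. ∎

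**Lemma 8.** *A good map $\theta:A\to A'$ extends to a good map on any strong space $B\supseteq A$.*

*Proof.* By induction on $\dim B/A$, it suffices to extend $\theta$ to some strong $B_1$ with $A\subsetneq B_1\subseteq B$. If some space $B_1$ in this range has $\delta(B_1)=\delta(A)$, use Lemma 7.

Otherwise take $b\in B\setminus A$ and put $B_1=A+\mathbb Qb$. Then $\delta(B_1)=\delta(A)+1$, so $b$ and $\exp b$ are algebraically independent over $F_A$. For any space $B_2\supseteq B_1$, submodularity and the strength of $B$ give
$$\delta(B_2)\ge\delta(B_2\cap B)\ge\delta(A)+1 .$$
So $B_1$ is strong. Choose $b'$ for $A'$ by Lemma 6. Extend $\theta$ by $b\mapsto b'$ and $\exp(b/N)\mapsto\exp(b'/N)$ for all $N$, and then to the algebraic closures. ∎

### 5.3 Conclusion

Every space lies in a strong space, and inverses of good maps are good. So by Lemma 8, the restrictions $\theta|_A$ of good maps form a back-and-forth system for the language of $\varphi$, written relationally. They fix the parameters of $\varphi$, and therefore preserve $\varphi$.

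Let $x,y\in\mathbb C\setminus K$. Apply Lemma 6 with $A=C$, once to $x$ and once to $y$. It gives a good map $C+\mathbb Qx\to C+\mathbb Qy$ with $x\mapsto y$ and $\exp(x/N)\mapsto\exp(y/N)$. Hence $\varphi(x)\leftrightarrow\varphi(y)$ holds in the ultrapower, and so in $\mathbb C$. The set defined by $\varphi$ either lies in $K$ or contains $\mathbb C\setminus K$. This proves Theorem A. ∎

## 6. What remains

Theorem B gives no control on the centre of the polydisc. To obtain exponential-algebraic closedness for $H=1$ from it, one would need the polydisc to meet $(2\pi i\mathbb Z)^n$ when $V$ is free.

Theorem A does not formally imply the case $H=1$ either, because $\exp$ is not first-order definable in $\mathbb C_q$. Indeed, take $x\notin C$ and $0\ne\ell\in Z_0$. The good map that fixes $x$ and sends $\exp(x/N)$ to $q^{\ell/N}\exp(x/N)$ shows, by Lemma 8, that $(x,\exp x)$ and $(x,q^\ell\exp x)$ have the same type over $C$.

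Among countable groups $H$, quasiminimality of $\mathbb C_H$ now remains open only for subgroups of the unit circle.

## References

- **[AKM]** V. Aslanyan, J. Kirby, V. Mantova, *A geometric approach to some systems of exponential equations*, Int. Math. Res. Not. (2023).
- **[Ax]** J. Ax, *On Schanuel's conjectures*, Ann. of Math. 93 (1971).
- **[BK]** M. Bays, J. Kirby, *Pseudo-exponential maps, variants, and quasiminimality*, Algebra Number Theory 12 (2018).
- **[BZ]** M. Bays, B. Zilber, *Covers of multiplicative groups of algebraically closed fields of arbitrary characteristic*, Bull. London Math. Soc. 43 (2011).
- **[Bo]** G. Boxall, *A special case of quasiminimality*, Q. J. Math. 71 (2020).
- **[BM]** W. D. Brownawell, D. Masser, *Zero estimates with moving targets*, J. London Math. Soc. 95 (2017).
- **[Del]** P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- **[Dem]** S. Dembner, *An entire function that violates quasiminimality*, arXiv:2610.08071.
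- **[Ga]** F. Gallinaro, *Exponential sums equations and tropical geometry*, Selecta Math. 29 (2023).
- **[GK]** F. Gallinaro, J. Kirby, *Quasiminimality of complex powers*, arXiv:2304.06450.
- **[K09]** J. Kirby, *The theory of the exponential differential equations of semiabelian varieties*, Selecta Math. 15 (2009).
- **[K10]** J. Kirby, *Exponential algebraicity in exponential fields*, Bull. London Math. Soc. 42 (2010).
- **[K19]** J. Kirby, *Blurred complex exponentiation*, Selecta Math. 25 (2019).
- **[MM]** V. Mantova, D. Masser, *Polynomial-exponential equations: some new cases of solvability*, Proc. London Math. Soc. 129 (2024).
- **[Mu]** K. Murota, *Computing the degree of determinants via combinatorial relaxation*, SIAM J. Comput. 24 (1995).
- **[ZS]** O. Zariski, P. Samuel, *Commutative Algebra*, Vol. II, Van Nostrand, 1960.
- **[Z]** B. Zilber, *Pseudo-exponentiation on algebraically closed fields of characteristic zero*, Ann. Pure Appl. Logic 132 (2005).
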